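\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}

\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\GL}{\mathbf{GL}}
\newcommand{\PGL}{\mathbf{PGL}}
\newcommand{\defn}[1]{\emph{#1}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
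\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\uRep}{\underline{Rep}}
\DeclareMathOperator{\tr}{tr}

\title[The classification of interpolation categories]{Fourth tensor powers and the \\ classification of interpolation categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Many pre-Tannakian categories, such as Deligne's $\uRep(\fS_t)$, are limits of representation categories of groups. We determine the building blocks of all such limits, in every characteristic: each simple object is induced from a tensor product of pieces that have bounded dimension or come from classical, alternating, or Heisenberg groups. In characteristic zero we prove the converse. As a consequence, for every complex representation $V$ of every group, the length of $V^{\otimes n}$ is at most $2^{cn^2}$, where $c$ depends only on the length of $V^{\otimes 4}$. The proofs use the classification of finite simple groups.
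\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The oldest source of pre-Tannakian categories of superexponential growth is interpolation. One starts with representations $V_i$ of groups $G_i$ whose tensor powers decompose in a uniform way, and passes to a limit. This has been carried out for symmetric and classical groups \cite{Deligne}, finite classical groups \cite{Knop, HS}, and wreath products \cite{Mori}. Etingof and Snowden \cite{ES} recently computed the Drinfeld centers of several of these categories. They found that the known interpolation categories behave quite differently from newer examples, such as the Delannoy category. To turn observations of this kind into theorems, one must know which interpolation categories exist. This paper answers that question for categories interpolating groups.

\subsection{Fourth tensor powers}

Our first result can be stated without categories. Representations are finite dimensional, and $\ell(V)$ is the length of $V$.

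\begin{theorem} \label{mainthm1}
For every $C$ there is a constant $c$ with the following property. If $G$ is any group and $V$ is a complex representation of $G$ with $\ell(V^{\otimes 4}) \le C$, then $\ell(V^{\otimes n}) \le 2^{cn^2}$ for all $n \ge 1$.
\end{theorem}

The constant depends on neither $G$ nor $\dim{V}$. For a compact group, the theorem says that the eighth moment of a character bounds all of its moments. One cannot replace $V^{\otimes 4}$ by $V^{\otimes 3}$, or $n^2$ by a function of smaller order (\S \ref{ss:sharp}).

\subsection{The structure theorem}

Theorem~\ref{mainthm1} comes from a structure theorem that holds over any algebraically closed field $k$. Let $p \ge 0$ be the characteristic of $k$. By a \defn{simple group} we mean a non-abelian finite simple group or a connected almost simple algebraic group over $k$.

\begin{definition} \label{defn:basic}
An irreducible projective representation $W$ of a simple group $S$ is \defn{$c$-basic} if one of the following holds:
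\begin{enumerate}[(B1)]
\item We have $\dim{W} \le c$.
\item The group $S$ is a classical algebraic group, or a finite classical group in characteristic $p$, with natural module $U$. Moreover, $W$ is a tensor product of at most $c$ Frobenius twists of composition factors of $(k \oplus U \oplus U^*)^{\otimes c}$. (If $p=0$, omit the twists.)
\item The group $S$ is alternating, or is a classical group over a field of order at most $c$ and characteristic different from $p$. Moreover, $\End(W)$ is a quotient of $(k \oplus k[T])^{\otimes c}$, where $T$ is the set of 3-cycles or long root elements of $S$.
\end{enumerate}
\end{definition}

\begin{definition} \label{defn:standard}
A projective representation $W$ of a group $H$ is \defn{$c$-elementary} if the Zariski closure of the image of $H$ in $\PGL(W)$ has a closed normal subgroup $N$ that acts irreducibly and satisfies one of the following:
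\begin{enumerate}[(E1)]
\item $N$ is a product of at most $c$ commuting simple groups, and $W$ is an outer tensor product of $c$-basic representations of them.
\item $N$ is finite and abelian, and $H$ has at most $c$ orbits on $N^3$.
\end{enumerate}
An irreducible representation $V$ of $G$ is \defn{$c$-standard} if $V \cong \Ind_H^G(W)$, where $G$ has at most $c$ orbits on $(G/H)^4$, and $W$ is projectively a tensor product of at most $c$ representations of $H$ that are $c$-elementary.
\end{definition}

In case (E2), $W$ is the Schr\"odinger representation of a finite Heisenberg group. The sets $G/H$ that appear are towers of primitive permutation groups from a known list, again made of alternating and classical groups (\S \ref{ss:perm}).

\begin{theorem} \label{mainthm2}
For every $C$ there is a constant $c$, independent of $k$, with the following property. If $V$ is an irreducible $k$-representation of a group and $\End(V) \otimes \End(V)$ has length at most $C$, then $V$ is $c$-standard.
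\end{theorem}

\subsection{Interpolation categories}

Let $G_i$ be a sequence of groups, let $k_i$ be a sequence of algebraically closed fields, and fix a non-principal ultrafilter. The ultraproduct of the categories $\Rep_{k_i}(G_i)$ is a rigid abelian symmetric tensor category. An object $X=(V_i)$ has length $m$ if and only if almost every $V_i$ has length $m$. By an \defn{interpolation category} we mean a finitely generated tensor subcategory of such an ultraproduct in which every object has finite length. Deligne's categories at transcendental parameters arise with $k_i=\bC$. Other parameters, and versions in positive characteristic, arise from modular representations \cite{Harman}.

\begin{theorem} \label{mainthm3}
Let $X=(V_i)$ be an object of an ultraproduct as above.
\begin{enumerate}
\item If $X$ is a simple object of an interpolation category, then there is a $c$ such that almost every $V_i$ is $c$-standard.
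\item If $k_i=\bC$ for all $i$, then the following are equivalent:
\begin{enumerate}[(i)]
\item $X$ generates an interpolation category.
\item $X^{\otimes 4}$ has finite length.
\item There is a $c$ such that almost every $V_i$ has length at most $c$ and has $c$-standard composition factors.
\end{enumerate}
When these hold, $\ell(X^{\otimes n}) \le 2^{c'n^2}$ for some $c'$.
\end{enumerate}
\end{theorem}

Thus interpolation has no unknown building blocks. Case (B1) gives algebraic groups, and (B2) gives Deligne's categories for the classical groups. In (B3), the algebra $\End(W)$ belongs to an interpolation category for symmetric or finite classical groups. Case (E2) gives oscillator representations, and the induction step generalizes the wreath product. The theorem does not enumerate the ways in which these blocks can be linked inside a single group.

The growth bound answers, for interpolation categories of complex representations, Etingof's question of how fast tensor powers can grow \cite{Snowden}. Knop's categories already have the largest possible order of growth, and the doubly exponential categories of \cite{Snowden} cannot be obtained in this way. We give an application to Drinfeld centers in \S \ref{ss:center}.

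\subsection{Overview of method}

We first decompose $V$ by Clifford theory, as in Aschbacher's theorem \cite{Aschbacher}. The hypothesis bounds the number of steps, and leaves a simple or abelian normal subgroup acting irreducibly.

To handle a simple group, we use the algebra structure on $\End(W)$ and avoid character tables. If an algebra of bounded length is generated by a subrepresentation, then it is spanned by products of boundedly many elements of that subrepresentation. We apply this to the Lie algebra, or to the span of a small conjugacy class. For a finite group of Lie type in cross characteristic, we must also bound the size of the field. We do this by computing the minimal polynomial of one torus element in two ways.

For the converse, we show by H\"older's inequality that bounds on moments survive tensor products and induction. This spares us any analysis of how the building blocks interact.

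\subsection{Related work}

The closest results concern two special cases. The first is permutation representations. Kantor, Liebeck, and Macpherson \cite{KLM} classified primitive groups with few orbits on tuples, and we use their theorem. Cherlin and Hrushovski \cite{CH} developed the general theory of finite structures with few 4-types, where bounds of the form $2^{cn^2}$ also appear.

The second is the case of minimal moments. Guralnick and Tiep \cite{GT} proved Larsen's conjecture by determining the subgroups of a classical group that have the same eighth moment as the full group. They also begin with an Aschbacher-type reduction. We allow an arbitrary bound on the eighth moment, but we give no explicit constants and do not recover their small exceptions. We know of no earlier form of Theorems~\ref{mainthm1} and~\ref{mainthm2} for general linear representations.

\subsection{Notation}

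We use the following throughout:
\begin{description}[align=right,labelwidth=2.5cm,leftmargin=!]
\item[$k$] an algebraically closed field of characteristic $p \ge 0$
\item[$\ell_G(M)$] the length of a representation $M$ of $G$
\item[$\End(W)$] the algebra of all linear endomorphisms of $W$
\item[$s_n(\Omega)$] the number of orbits on $\Omega^n$, for a finite $G$-set $\Omega$
\end{description}
A quantity is \defn{bounded} if it is bounded by a function of the constant $C$ or $c$ in the statement being proved.

\section{Background}

In this section, we collect some elementary facts about length and projective representations, and recall the theorem on primitive permutation groups that we need.

\subsection{Length}

The following three facts come from Schur's lemma, Clifford's theorem, and the exactness of induction.
\begin{enumerate}[(L1)]
\item We have $\dim \End_G(M) \le \ell_G(M)^2$. If $M$ is semi-simple then $\ell_G(M) \le \dim \End_G(M)$.
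\item If $H \subset G$ is normal of finite index then $\ell_H(M) \le [G:H] \, \ell_G(M)$.
\item If $H \subset G$ has finite index then $\ell_H(M) \le \ell_G(\Ind_H^G{M})$.
\end{enumerate}
Lengths do not change when a linear group is replaced by its Zariski closure.

\begin{lemma} \label{lem:gen}
Let $H$ act by automorphisms on a finite dimensional algebra $E$, with $\ell_H(E) \le C$. Suppose a subrepresentation $M$ generates $E$ as a unital algebra. Then multiplication gives a surjection $(k \oplus M)^{\otimes C} \to E$.
\end{lemma}

\begin{proof}
Let $E_j$ be the span of the products of at most $j$ elements of $M$. These form an increasing chain of subrepresentations, so $E_j=E_{j+1}$ for some $j \le C$. Then $E_j$ contains~1 and is stable under multiplication by $M$, and so $E_j=E$.
\end{proof}

\subsection{Projective representations}

A projective representation $W$ of $H$ is the same as an action of $H$ on $\End(W)$ by algebra automorphisms. We say that $W$ is \defn{primitive} if it is irreducible and has no non-trivial direct sum decomposition whose summands are permuted by $H$. An $H$-stable unital matrix subalgebra of $\End(W)$ has an $H$-stable commutant. It therefore gives a factorization $W=W' \otimes W''$ of projective representations. If $W$ is primitive then so are $W'$ and $W''$.

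\begin{lemma} \label{lem:clifford}
Let $W$ be primitive and let $N$ be a normal subgroup of $H$. Then $W=W' \otimes W''$, where $N$ acts irreducibly on $W'$ and trivially on $\End(W'')$.
\end{lemma}

\begin{proof}
By Clifford's theorem, $W$ is semi-simple for the preimage of $N$ in $\GL(W)$. The isotypic components are permuted by $H$, so there is only one. Hence the preimage spans an $H$-stable matrix subalgebra.
\end{proof}

\begin{lemma} \label{lem:factors}
Let $W=W_1 \otimes \cdots \otimes W_m$, with $\dim{W_j}>1$ for all $j$. Suppose $H$ acts projectively on $W$ and permutes the subalgebras $\End(W_j)$. Then $m<\ell_H(\End(W))$.
\end{lemma}

\begin{proof}
Let $F_i$ be the sum of the subalgebras $\bigotimes_{j \in J} \End(W_j)$ over all sets $J$ with $\# J \le i$. Then $0 \ne F_0 \subsetneq F_1 \subsetneq \cdots \subsetneq F_m$ is a chain of subrepresentations.
\end{proof}

We will also use the following observation. Suppose $S \subset \PGL(W)$ is perfect and $g \in \PGL(W)$ centralizes $S$. The commutator of lifts defines a homomorphism $S \to k^{\times}$, which is trivial. Thus lifts of $g$ commute with lifts of elements of $S$. In particular, if $S$ is irreducible then $g=1$.

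\subsection{Permutation groups} \label{ss:perm}

Primitive permutation groups with a bounded number of orbits on 5-tuples were classified in \cite{KLM}, and Macpherson \cite{Macpherson} replaced 5 by 4; see also \cite{CH}. Apart from groups of bounded degree, they are obtained by product actions from alternating groups acting on small subsets, from classical groups over bounded fields acting on small subspaces and related sets, and from affine groups with essentially classical linear part. We need only the following consequence, which one reads from the list using Witt's theorem.

\begin{theorem}[\cite{KLM, Macpherson}] \label{thm:klm}
For every $C$ there is a $c$ such that any finite primitive $G$-set $\Omega$ with $s_4(\Omega) \le C$ satisfies $s_n(\Omega) \le 2^{cn^2}$ for all $n \ge 1$.
\end{theorem}

\section{Simple groups} \label{s:simple}

In this section, we prove the following proposition. It requires a bound only on the length of $\End(W)$.

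\begin{proposition} \label{prop:simple}
Let $S \subset H$ be closed subgroups of $\PGL(W)$. Suppose that $S$ is simple, is normal in $H$, and acts irreducibly, and that $\ell_H(\End(W)) \le C$. Then $W$ is a $c$-basic representation of $S$, with $c$ bounded.
\end{proposition}

\subsection{Set-up}

Put $E=\End(W)$. The centralizer of $S$ in $H$ is trivial, so $H$ embeds into $\Aut(S)$. If $S$ is finite of bounded order then $\dim{W}$ is bounded and (B1) holds. We may therefore discard finitely many finite groups. By the classification of finite simple groups, we may assume that a finite $S$ is alternating of degree at least~8, or is of Lie type with no exceptional Schur multiplier. We refer to \cite{GLS} for the standard facts about these groups used below.

Suppose $S$ is of Lie type over $\bF_q$, with $q=r^f$ and $r$ prime. We let $H_1$ be the group of elements of $H$ that induce inner-diagonal automorphisms. This is a normal subgroup of index at most $6f$.

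\subsection{Algebraic groups}

Let $\bG$ be a simply connected almost simple group over $k$, and let $L(\lambda)$ be its simple module of highest weight $\lambda$. When $p=0$ we call every dominant weight restricted.

\begin{lemma} \label{lem:weight}
Suppose $\lambda$ is restricted and $\ell_{\bG}(\End(L(\lambda))) \le C$. Then $\dim{L(\lambda)} \le (1+\dim{\bG})^C$. If $\bG$ is classical of rank greater than $2C+1$, then $L(\lambda)$ is a composition factor of $(k \oplus U \oplus U^*)^{\otimes C}$.
\end{lemma}

\begin{proof}
The Lie algebra $\fg$ acts irreducibly on $L(\lambda)$; for $p>0$ this is Curtis's theorem \cite[II.3.15]{Jantzen}. By Lemma~\ref{lem:gen}, $\End(L(\lambda))$ is a quotient of $(k \oplus \fg)^{\otimes C}$. This proves the first statement. It also shows that the highest weight $\mu=\lambda-w_0\lambda$ of $\End(L(\lambda))$ is a sum of at most $C$ roots. For a classical group, this gives $\sum \vert \mu_i \vert \le 2C$ in the usual coordinates.

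In type $A_{n-1}$ we have $\mu_i=\lambda_i-\lambda_{n+1-i}$. Normalize $\lambda$ so that $\lambda_{\lceil n/2 \rceil}=0$. Then $\sum \vert \lambda_i \vert=\frac{1}{2} \sum \vert \mu_i \vert \le C$. In types $B_n$, $C_n$, and $D_n$ we have $\mu_i=2\lambda_i$ for $i<n$. These are weakly decreasing non-negative integers, and $n>2C+1$, so $\lambda_{n-1}=\lambda_n=0$. Thus $\lambda$ is a partition of size at most $C$. In each case, $\lambda$ is the highest weight of a tensor product of exterior powers of $U$ and $U^*$ of total degree at most $C$. The result follows.
\end{proof}

Suppose now that $S$ is algebraic, with simply connected cover $\bG$. Then $[H:S] \le 6$, and so $\ell_{\bG}(E) \le 6C$. If $p=0$ then Lemma~\ref{lem:weight} finishes the proof. If $p>0$ then Steinberg's theorem \cite{Steinberg} gives $W=\bigotimes_i L(\lambda_i)^{(p^i)}$, with each $\lambda_i$ restricted. The number of non-trivial factors is bounded by Lemma~\ref{lem:factors}, and Lemma~\ref{lem:weight} applies to each factor. We obtain (B1) if the rank of $\bG$ is bounded, and (B2) otherwise.

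\subsection{Defining characteristic}

Suppose $S$ is finite of Lie type and $r=p$. Let $\bG$ be the corresponding simply connected group. By \cite{Steinberg}, we have
\begin{displaymath}
W=\bigotimes_{i=0}^{f-1} W_i, \qquad W_i=L(\lambda_i)^{(p^i)},
\end{displaymath}
for unique restricted weights $\lambda_i$. (For the Suzuki and Ree groups, one requires the $\lambda_i$ to be supported on the short simple roots.) Let $m$ be the number of non-trivial factors.

Let $H' \subset H$ be the group of elements that are products of inner-diagonal automorphisms and powers of the $p$-power Frobenius. This is normal of index at most~6. Taking the exponent of Frobenius defines a homomorphism $H' \to \bZ/f$, whose kernel contains $H_1$ with index at most~3.

Suppose $h \in H'$ maps to $a \in \bZ/f$. Twisting by $h$ carries $W_i$ to a module of the same form, with the index $i$ shifted by $a$. Since the twist of $W$ is isomorphic to $W$, uniqueness shows that the twist of $W_i$ is $W_{i+a}$. The tensor product of these isomorphisms induces the same automorphism of $S$ as $h$, and so it equals $h$ in $\PGL(W)$. We conclude that $H'$ permutes the subalgebras $\End(W_i)$, by translation of indices.

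Lemma~\ref{lem:factors} now gives $m \le 6C$. The image of $H'$ in $\bZ/f$ acts freely on the $m$ non-trivial factors, so $[H:H_1] \le 18m$. Hence $\ell_{H_1}(E)$ is bounded. The group $H_1$ acts on each $\End(L(\lambda_i))$ through the adjoint group of $\bG$, and so $\ell_{\bG}(\End(L(\lambda_i)))$ is bounded. Lemma~\ref{lem:weight} again gives (B1) or (B2).

\subsection{Cross characteristic}

Suppose $S$ is finite of Lie type and $r \ne p$. The derived subgroup of the preimage of $S$ in $\GL(W)$ is a perfect central extension of $S$, whose center has order prime to $r$. Every $r$-subgroup of $S$ has a unique lift to an $r$-subgroup of this extension, and these lifts are compatible with conjugation by $H$. We use them without further comment.

\begin{lemma} \label{lem:field}
The number $q$ is bounded.
\end{lemma}

\begin{proof}
We choose a subgroup $Z \cong \bF_q$ of $S$, a parabolic subgroup $P=Q \rtimes L$ of $H_1$ with unipotent radical $Q$, and a central element $h$ of the Levi subgroup $L$, such that:
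\begin{enumerate}
\item $P$ normalizes $Z$ and acts on it by scalars, and $Q$ centralizes $Z$.
\item $h$ acts on $Z$ by a scalar of order at least $(q-1)/2$.
\item $\#(P \backslash H_1/P) \le d$, for an absolute constant $d$.
\end{enumerate}
If $S$ is not a Suzuki or Ree group, let $Z$ be the root subgroup of the highest root $\alpha$, and let $h=\alpha^{\vee}(a)$ for a generator $a$ of $\bF_q^{\times}$. For a classical group, let $P$ be the normalizer of $Z$. This is the stabilizer of an isotropic point, an isotropic line, or an incident point and hyperplane, and so (c) holds. For an exceptional group, let $P$ be a Borel subgroup; then (c) holds because the Weyl group has bounded order. For a Suzuki or Ree group, let $P$ be a Borel subgroup and let $Z$ be the center of $Q$. The torus permutes the non-identity elements of $Z$ transitively through a cyclic group, and we choose $h$ mapping to a generator.

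Let $A \subset E$ be the span of $Z$. It has a basis consisting of the projections $e_{\chi}$ onto the non-zero weight spaces of $Z$ in $W$, and $P$ permutes this basis. Some non-trivial $\chi$ occurs, and its orbit under $h$ has at least $(q-1)/2$ elements. Hence the minimal polynomial of $h$ on $A$ has degree at least $(q-1)/2$.

Let $M \subset E$ be the $H_1$-submodule generated by $A$. It is a quotient of $\Ind_P^{H_1}{A}$. Since $P$ acts on $A$ through an abelian quotient of $P/Q$, every composition factor of $M$ is a subquotient of $\Ind_P^{H_1}{\theta}$ for some linear character $\theta$ of $P/Q$.

Consider the $Q$-invariants in $\Ind_P^{H_1}{\theta}$, regarded as functions on $H_1$. Each double coset has the form $PwP=QLwP$, where $w$ normalizes the torus. Since $h$ is central in $L$, it acts on the invariant functions supported on $PwP$ by the scalar $\theta(w^{-1}hw)^{\pm 1}$. Thus $h$ satisfies a polynomial of degree at most $d$ on $(\Ind_P^{H_1}{\theta})^Q$.

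Taking $Q$-invariants is exact, as $r \ne p$. Therefore $h$ satisfies a polynomial of degree at most $d \cdot \ell_{H_1}(M)$ on $M^Q$. Since $A \subset M^Q$, we find
\begin{displaymath}
(q-1)/2 \le d \cdot \ell_{H_1}(E) \le 6dfC.
\end{displaymath}
As $f \le \log_2{q}$, this bounds $q$.
\end{proof}

Since groups of bounded order have been discarded, we may now assume that $S$ is classical of large rank. The set $T$ of long root elements is then stable under $\Aut(S)$, and it generates $S$. The span of $T$ in $E$ is therefore an $H$-submodule that generates the algebra $E$. It is a quotient of $k[T]$, so Lemma~\ref{lem:gen} gives (B3).

\subsection{Alternating groups}

If $S$ is alternating, its Schur multiplier has order~2. Each 3-cycle thus has a unique lift of order~3 to the perfect central extension in $\GL(W)$. The argument of the previous paragraph applies to the set $T$ of 3-cycles, and gives (B3). This completes the proof of Proposition~\ref{prop:simple}.

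\section{The structure theorem} \label{s:structure}

In this section, we prove Theorem~\ref{mainthm2}. For a projective representation $W$ of $H$, put
\begin{displaymath}
\kappa(W)=\ell_H(\End(W) \otimes \End(W)).
\end{displaymath}
Note that $\ell_H(\End(W)) \le \kappa(W)$.

\subsection{Irreducible normal subgroups}

We first treat the two situations to which the general case will be reduced.

\begin{lemma} \label{lem:heis}
Let $N$ be a finite abelian normal subgroup of $H \subset \PGL(W)$ that acts irreducibly. Then $\dim (\End(W)^{\otimes n})^H$ is the number of orbits of $H$ on $N^{n-1}$.
\end{lemma}

\begin{proof}
Choose a lift $e_a$ of each $a \in N$. These span $\End(W)$. Each $e_a$ is an eigenvector for conjugation by $N$, with some character $\chi_a$. The map $a \mapsto \chi_a$ is a homomorphism, and it is injective by Schur's lemma. Thus the $e_a$ form a basis, and the $N$-invariants in $\End(W)^{\otimes n}$ have a basis of tensors $e_{a_1} \otimes \cdots \otimes e_{a_n}$ with $a_1 \cdots a_n=1$. Rescale each such tensor so that the product of its factors is the identity of $\End(W)$. The resulting basis is permuted by $H$, and is indexed by $N^{n-1}$.
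\end{proof}

\begin{lemma} \label{lem:elem}
Let $N \subset H$ be closed subgroups of $\PGL(W)$, with $N$ normal and irreducible, and suppose $\kappa(W) \le C$. If $N$ is finite abelian then (E2) holds with $c$ bounded. If $N$ is a product of commuting simple groups that are permuted by $H$, then (E1) holds with $c$ bounded.
\end{lemma}

\begin{proof}
Put $E=\End(W)$. This is self-dual, so (L1) gives
\begin{displaymath}
\dim (E^{\otimes 4})^H=\dim \End_H(E \otimes E) \le C^2.
\end{displaymath}
The abelian case now follows from Lemma~\ref{lem:heis}.

Suppose $N=S_1 \cdots S_m$. Lifts of distinct factors commute, so $W=W_1 \otimes \cdots \otimes W_m$, where $\End(W_j)$ is the span of $S_j$. The group $H$ permutes these subalgebras, and so $m<C$ by Lemma~\ref{lem:factors}. Let $H'$ be the kernel of this permutation action. By (L2), we have $\ell_{H'}(\End(W_j)) \le C \cdot C!$. Apply Proposition~\ref{prop:simple} to the images of $S_j$ and $H'$ in $\PGL(W_j)$.
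\end{proof}

\subsection{Proof of Theorem~\ref{mainthm2}}

Let $V$ be an irreducible representation of $G$ with $\kappa(V) \le C$. We proceed in three steps.

\textit{(a) Induction.} Choose a decomposition $V=\bigoplus_{x \in \Omega} W_x$ permuted by $G$, with as many non-zero summands as possible. Let $W$ be one summand and let $H$ be its stabilizer. Then $V=\Ind_H^G{W}$, and $W$ is primitive by maximality. The projections onto the summands span a copy of $k[\Omega]$ in $\End(V)$, so $k[\Omega^2]$ has length at most $C$. By (L1), we have
\begin{displaymath}
s_4(\Omega)=\dim \End_G(k[\Omega^2]) \le C^2.
\end{displaymath}
Moreover, $\bigoplus_x \End(W_x)^{\otimes 2}$ is a subrepresentation of $\End(V)^{\otimes 2}$, and is induced from $\End(W)^{\otimes 2}$. Thus $\kappa(W) \le C$ by (L3).

\textit{(b) Tensor factors.} If $\dim{W}=1$ we are done. Otherwise, write $W=W_1 \otimes \cdots \otimes W_m$, where the $W_j$ are projective representations of $H$ of dimension greater than one and $m$ is as large as possible. We have $m<C$ by Lemma~\ref{lem:factors}. Each $W_j$ is primitive, has no further factorization, and satisfies $\kappa(W_j) \le C$.

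\textit{(c) The normal subgroup.} Fix $j$, and let $\Gamma$ be the Zariski closure of the image of $H$ in $\PGL(W_j)$. By Lemma~\ref{lem:clifford}, every non-trivial normal subgroup of $\Gamma$ acts irreducibly.

Suppose $\Gamma$ is infinite, and let $N$ be its identity component. The radical of $N$ is normal in $\Gamma$ and fixes a line, so it is trivial. Thus $N$ is a product of commuting simple groups permuted by $\Gamma$. If $\Gamma$ is finite, let $N$ be a minimal normal subgroup. This is abelian, or is a product of simple groups permuted by $\Gamma$. In every case, Lemma~\ref{lem:elem} shows that $W_j$ is $c$-elementary for a bounded $c$. Hence $V$ is $c$-standard. \qed

\medskip

Theorem~\ref{mainthm3}(a) follows at once. If $X=(V_i)$ is a simple object of an interpolation category, then almost every $V_i$ is irreducible and has $\kappa(V_i)=\ell((X \otimes X^*)^{\otimes 2})$.

\section{Moments} \label{s:moments}

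In this section, we work over $\bC$. We show that standard representations have bounded moments, and deduce the remaining theorems.

\subsection{Tame representations}

Let $W$ be a semi-simple representation of a group $G$, possibly projective. Replacing $G$ by the Zariski closure of its image, we may assume that $G$ is reductive. Let $K$ be a maximal compact subgroup, with its Haar probability measure. For $m \ge 1$, put
\begin{displaymath}
I_m(W)=\int_K \vert \tr(g \mid W) \vert^m \, dg.
\end{displaymath}
In the projective case we use unitary lifts. We have $I_{2n}(W)=\dim (\End(W)^{\otimes n})^G$. For a finite $G$-set $\Omega$, we have $I_m(\bC[\Omega])=s_m(\Omega)$.

We say that a class of representations, of varying groups, is \defn{tame} if there is a single $c$ such that $I_m(W) \le 2^{cm^2}$ for every member $W$ and every $m \ge 1$. Since $I_m^2 \le I_{2m}$, it suffices to check this for even $m$. We call a class of finite $G$-sets tame if the class of permutation representations is tame.

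\begin{lemma} \label{lem:tame}
Tameness is preserved by taking duals and summands, and by taking direct sums and tensor products of boundedly many representations. A class of representations $W$ is tame if the class of algebras $\End(W)$ is tame, or if each $W$ has a restriction to a reductive subgroup and these restrictions form a tame class.
\end{lemma}

\begin{proof}
The number $I_{2n}$ is unchanged by duality. It can only decrease when we pass to a summand or enlarge the group. Direct sums are handled by Minkowski's inequality. For tensor products, we have $I_m(W \otimes W')^2 \le I_{2m}(W) I_{2m}(W')$ by the Cauchy--Schwarz inequality. Finally, $I_m(\End(W))=I_{2m}(W)$.
\end{proof}

The next lemma is the key point. It needs no information about how the conjugates of $W$ are related to one another.

\begin{lemma} \label{lem:induce}
Let $H \subset G$ be a closed subgroup of finite index, and let $W$ be a representation of $H$. Then
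\begin{displaymath}
I_m(\Ind_H^G{W})^2 \le s_{2m-1}(G/H) \cdot I_{2m}(W).
\end{displaymath}
In particular, inducing a tame class along a tame class of sets gives a tame class.
\end{lemma}

\begin{proof}
Put $\Omega=G/H$ and write $\Ind_H^G{W}=\bigoplus_{x \in \Omega} W_x$. The group $K$ is transitive on $\Omega$, and $K_0=K \cap H$ is a maximal compact subgroup of $H$. Let $\phi(g)$ be the number of fixed points of $g$ on $\Omega$. H\"older's inequality gives
\begin{displaymath}
\Big\vert \sum_{gx=x} \tr(g \mid W_x) \Big\vert^m \le \phi(g)^{m-1} \sum_{gx=x} \vert \tr(g \mid W_x) \vert^m.
\end{displaymath}
Integrate over $K$. Frobenius reciprocity and the Cauchy--Schwarz inequality give
\begin{displaymath}
I_m(\Ind_H^G{W}) \le \int_{K_0} \phi(g)^{m-1} \vert \tr(g \mid W) \vert^m \, dg \le \Big( \int_{K_0} \phi^{2m-2} \Big)^{1/2} I_{2m}(W)^{1/2}.
\end{displaymath}
By Frobenius reciprocity again, $\int_{K_0} \phi^{2m-2}=\int_K \phi^{2m-1}=s_{2m-1}(\Omega)$.
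\end{proof}

\subsection{Permutation representations}

Lemma~\ref{lem:induce} removes the primitivity hypothesis from Theorem~\ref{thm:klm}; compare \cite{CH}.

\begin{proposition} \label{prop:perm}
The class of finite transitive $G$-sets $\Omega$ with $s_4(\Omega) \le C$ is tame.
\end{proposition}

\begin{proof}
We may assume $G$ is finite. Write $\Omega=G/H_0$, and choose a chain $H_0 \subsetneq \cdots \subsetneq H_r=G$ with each group maximal in the next. This gives a strictly increasing chain of invariant equivalence relations on $\Omega$, and so $r<s_2(\Omega) \le C$.

The primitive $H_{j+1}$-set $H_{j+1}/H_j$ is a fiber of $G/H_j \to G/H_{j+1}$. Two tuples in this fiber that lie in the same $G$-orbit lie in the same $H_{j+1}$-orbit. Thus $s_4(H_{j+1}/H_j) \le s_4(G/H_j) \le C$, and these sets form a tame class by Theorem~\ref{thm:klm}. Now $\bC[\Omega]$ is obtained from the trivial representation of $H_0$ by inducing up the chain. Apply Lemma~\ref{lem:induce} at each of the $r$ steps.
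\end{proof}

\subsection{Standard representations}

We can now prove the converse of Theorem~\ref{mainthm2}.

\begin{proposition} \label{prop:converse}
For each $c$, the class of $c$-standard complex representations is tame.
\end{proposition}

\begin{proof}
We first consider basic representations. Case (B1) is clear.

For (B2), Lemma~\ref{lem:tame} reduces us to the natural module $U$ of a classical group. We claim that $I_{2n}(U) \le (2n)^{2n}$. This is clear if $\dim{U} \le 2n$. Otherwise, the first fundamental theorem of invariant theory shows that the invariants in $\End(U)^{\otimes n}$ are spanned by pairings, and there are at most $(2n)!$ of these.

For (B3), Lemma~\ref{lem:tame} reduces us to the $S$-set $T$. An $n$-tuple of 3-cycles is specified by $3n$ points, so $s_n(T) \le 2(3n)^{3n}$ for an alternating group. For a classical group over $\bF_q$, a long root element is specified by a scalar and two elements of the natural module or its dual. By Witt's theorem, the orbit of a tuple of such elements under the full isometry group is determined by their linear relations and the values of the form on them. (For a linear group, use $\GL$ and the evaluation pairing.) There are $q^{O(n^2)}$ possibilities, and each orbit splits into boundedly many orbits of $S$. Since $q \le c$, the sets $T$ form a tame class.

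Next we consider elementary representations. In case (E1), the restriction to $N$ is a tensor product of at most $c$ basic representations, and we apply Lemma~\ref{lem:tame}. In case (E2), let $N \rtimes H$ act on the set $N$ by affine transformations. Then $s_n(N)$ is the number of orbits of $H$ on $N^{n-1}$, so $s_4(N) \le c$, and $I_{2n}(W)=s_n(N)$ by Lemma~\ref{lem:heis}. Tameness follows from Proposition~\ref{prop:perm}.

Finally, let $V=\Ind_H^G{W}$ be $c$-standard. The representations $W$ form a tame class by Lemma~\ref{lem:tame}, and the sets $G/H$ do so by Proposition~\ref{prop:perm}. Lemma~\ref{lem:induce} completes the proof.
\end{proof}

\subsection{Proofs of Theorems~\ref{mainthm1} and~\ref{mainthm3}(b)}

Replacing $V$ by its semi-simplification does not change the length of any $V^{\otimes a} \otimes (V^*)^{\otimes b}$. We may thus assume that $V$ is semi-simple and $G$ is reductive. By (L1) and duality,
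\begin{equation} \label{eq:mixed}
\ell(V^{\otimes a} \otimes (V^*)^{\otimes b}) \le I_{2(a+b)}(V) \le \ell(V^{\otimes (a+b)})^2.
\end{equation}
Suppose $\ell(V^{\otimes 4}) \le C$. Then $V$ has at most $C$ irreducible summands, and by \eqref{eq:mixed} each summand $V'$ satisfies $\kappa(V') \le C^2$. Theorem~\ref{mainthm2} shows that each $V'$ is $c$-standard, with $c$ bounded. This proves (ii)$\Rightarrow$(iii) in Theorem~\ref{mainthm3}(b).

By Proposition~\ref{prop:converse} and Lemma~\ref{lem:tame}, sums of at most $c$ representations that are $c$-standard form a tame class. So \eqref{eq:mixed} bounds the length of $V^{\otimes a} \otimes (V^*)^{\otimes b}$ by $2^{c'(a+b)^2}$, with $c'$ bounded. This proves (iii)$\Rightarrow$(i), the growth bound, and Theorem~\ref{mainthm1}. The implication (i)$\Rightarrow$(ii) is trivial. \qed

\section{Further discussion}

We close with two examples, an application, and some questions that remain open.

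\subsection{Sharpness} \label{ss:sharp}

The following examples show that Theorem~\ref{mainthm1} is optimal in both respects mentioned in the introduction.

\begin{example}
Let $\Omega$ be the projective line over $\bF_q$. Let $G=(\bC^{\times})^{\Omega} \rtimes \PGL_2(\bF_q)$ act on $V=\bC[\Omega]$ by monomial matrices. Then $\dim \End_G(V^{\otimes n})$ is the number of orbits on pairs of $n$-tuples that are permutations of one another. The action on $\Omega$ is 3-transitive, so $\ell(V^{\otimes 3}) \le 30$ for all $q$. However, distinct orbits on 4-element subsets of $\Omega$ give distinct summands of $V^{\otimes 4}$. Thus $\ell(V^{\otimes 4}) \ge (q-2)/24$.
\end{example}

\begin{example}
Let $G=\GL_m(\bF_2)$ and $V=\bC[\bF_2^m]$. For $m \ge n$, the orbits on $n$-tuples of vectors correspond to the subspaces of $\bF_2^n$. Hence $\ell(V^{\otimes 4})$ is bounded independently of $m$, while $\ell(V^{\otimes n}) \ge 2^{\lfloor n^2/4 \rfloor}$ for $m \ge n$.
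\end{example}

\subsection{The Drinfeld center} \label{ss:center}

Etingof and Snowden \cite{ES} proved that the functor $\cT \to \cZ(\cT)$ is an equivalence for the Delannoy category and several others. Their examples suggest that this never happens for a non-trivial interpolation category. We can confirm this in the primitive case.

\begin{proposition}
Let $\cT$ be an interpolation category generated by $X=(V_i)$, where each $V_i$ is a primitive complex representation. If $X$ is not the unit object then $\cT \to \cZ(\cT)$ is not an equivalence.
\end{proposition}

\begin{proof}
Replace $G_i$ by the Zariski closure of its image in $\GL(V_i)$, and drop the index $i$. A finite dimensional conjugation-equivariant quotient algebra $R$ of $\cO(G)$ is an object of $\cZ(\Rep{G})$. Since $V$ is faithful, the half-braiding of $R$ with $V$ differs from the symmetry unless $R$ is a quotient of the functions on the identity element. The algebra $R$ is generated by the matrix coefficients of $V \oplus V^*$. By Lemma~\ref{lem:gen}, a sequence of such algebras of bounded length defines an object of $\cT$. It therefore suffices to find a non-trivial $R$ of bounded length.

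If $G$ is infinite, take $R=\cO(G)/\fm^2=\bC \oplus \fg^*$, where $\fm$ is the augmentation ideal. This has bounded length because $\fg \subset \End(V)$. If $G$ contains a non-identity scalar, take the functions on that point.

Otherwise $G$ is finite and embeds into $\PGL(V)$. Let $N$ be a minimal normal subgroup. By Lemma~\ref{lem:clifford}, $N$ acts faithfully and irreducibly on a tensor factor of $V$, and so Lemma~\ref{lem:elem} applies. If $N$ is abelian then $G$ has boundedly many orbits on $N^2$, and we take $R=\bC[N]$. If not, $N$ is a product of boundedly many isomorphic simple groups with basic representations. In case (B1), $N$ has bounded order by Jordan's theorem, and we again take $R=\bC[N]$. In the remaining case, let $T'$ be the union of the sets $T$ in the factors. Then $s_2(T')$ is bounded, as in the proof of Proposition~\ref{prop:converse}, and we take $R=\bC[T']$.
\end{proof}

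We have not proved this for imprimitive generators. We also do not know whether every interpolation category is $\mathcal{MZ}$-solvable in the sense of \cite{ES}.

\subsection{Other settings}

In positive characteristic we have proved only the necessary condition of Theorem~\ref{mainthm3}(a). The converse fails as stated, because a permutation module with boundedly many orbits on 4-tuples can be long: $k[\bF_p^m]$, for the affine group, is an example. It would be interesting to know whether geometries in the characteristic of $k$ are the only obstruction. We have also not considered ultraproducts of representation categories of supergroups.

\end{document}
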